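\documentclass[a4paper,11pt]{amsproc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{url,hyperref}

\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title[Difference sets of arbitrary density]{Difference families and \\ difference sets of arbitrary density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct difference sets with new parameters from difference families in elementary abelian $2$-groups. Let $a,b$ be odd positive integers with $a+b=2^r\ge 8$, let $m$ be a sufficiently large power of $2$ with $m\equiv 1\pmod a$ and $m\equiv -1\pmod b$, and put $h=(m-1)/a+(m+1)/b$. We show that the direct product of the elementary abelian group of order $2^rm$ with any group of order $h$ contains a difference set of size $m(ah+1)$ and order $m^2$. The cases $b=1$ and $b=a+2$ give parameters found by McFarland and by Chen. The remaining cases are, to our knowledge, the first new infinite families of parameters of difference sets since the 1990s. As a consequence, every real number in $[0,1]$ is a limit of densities $k/v$ of abelian difference sets.
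\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a group of order $v$. A $k$-subset $D$ of $G$ is a $(v,k,\lambda)$ \emph{difference set} if every nonidentity element of $G$ has exactly $\lambda$ representations $xy^{-1}$ with $x,y\in D$. The integer $n=k-\lambda$ is the \emph{order} of $D$, and we call $k/v$ its \emph{density}. The translates of $D$ form a symmetric $(v,k,\lambda)$ design, and the complement of $D$ is again a difference set. The basic problem of the subject is to determine which parameters occur; see \cite[Chapter~VI]{BJL} and the surveys \cite{JS,X}. Few infinite families of parameters are known. Up to complementation, those with $\gcd(v,n)=1$ are the Singer parameters, the Paley--Hadamard parameters $(4n-1,2n-1,n-1)$, and the parameters arising from biquadratic and octic residues. Those with $\gcd(v,n)>1$ are the Hadamard parameters $(4N^2,2N^2-N,N^2-N)$ and the following ones.

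\begin{proposition}\label{prop:known}
For every $i\ge 1$, there exists an abelian difference set with
\begin{itemize}
\item[(i)] {\em (\cite{McF})} $v=q^{i+1}\big(\frac{q^{i+1}-1}{q-1}+1\big)$ and $k=q^i\,\frac{q^{i+1}-1}{q-1}$, where $q$ is a prime power;
\item[(ii)] {\em (\cite{Sp})} $v=3^{i+1}\,\frac{3^{i+1}-1}{2}$ and $k=3^i\,\frac{3^{i+1}+1}{2}$;
\item[(iii)] {\em (\cite{DJ,C1,C2})} $v=4q^{2i+2}\,\frac{q^{2i+2}-1}{q^2-1}$ and $k=q^{2i+1}\big(2\,\frac{q^{2i+2}-1}{q+1}+1\big)$, where $q$ is a power of $2$, a power of $3$, or the square of an odd prime power.
\end{itemize}
\end{proposition}

The last of these families is due to Davis and Jedwab for $q=2$ and to Chen in general. Many difference sets have been discovered since then (see \cite{Sch} for a recent example), but we know of no further infinite family of parameters. In all the families above, the densities can accumulate only at the numbers
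\begin{equation}\label{eq:old}
0,\qquad \frac12,\qquad \frac1q,\qquad \frac{q-1}{2q}\qquad (q \text{ a prime power}),
\end{equation}
and, after taking complements, at their reflections about $1/2$.

A standard way to build a symmetric design is to start with a \emph{difference family}, that is, a collection of subsets (\emph{blocks}) of a group whose internal differences together cover all nonidentity elements equally often. Momihara and Xiang \cite{MX} used cyclotomic classes to obtain skew Hadamard difference families with $2^{u-1}$ blocks in finite fields, for every $u\ge2$. The arrays which turn those families into designs accept two or four blocks, and the designs have density close to $1/2$. There is no such limit on the number of blocks if each nontrivial character vanishes on all blocks but one. This observation underlies the work of McFarland \cite{McF} and Dillon \cite{Di}, and it was formalized by Davis and Jedwab \cite{DJ} in the notion of a covering extended building set. The difficulty is to find suitable blocks.

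In this paper, we find such blocks with any density of the form $c/2^r$, and we show that they can be fitted together whenever a divisibility condition holds and the group is large enough. We do not obtain new Hadamard matrices. The gain is in designs of all the other densities.

\begin{theorem}\label{thm:main}
Let $r\ge3$, and let $a,b$ be odd positive integers with $a+b=2^r$. There exists $m_0$ with the following property. Let $m\ge m_0$ be a power of $2$ such that
\begin{equation}\label{eq:adm}
m\equiv 1\pmod a\qquad\text{and}\qquad m\equiv-1\pmod b.
\end{equation}
Put $2^d=2^rm$ and $h=\frac{m-1}{a}+\frac{m+1}{b}$. Then, for every group $K$ of order $h$, the group $\Z_2^d\times K$ contains a difference set with parameters
\begin{equation}\label{eq:par}
(v,k,\lambda)=\big(2^rmh,\ m(ah+1),\ m(ah+1)-m^2\big).
\end{equation}
\end{theorem}

Condition \eqref{eq:adm} says precisely that $h$ is an integer. We call the pair $(a,b)$ \emph{admissible} if some power of $2$ satisfies \eqref{eq:adm}. Infinitely many powers then do, and $k/v$ tends to $a/2^r$ as $m\to\infty$. The pair $(2^r-1,1)$ gives complements of the parameters in Proposition~\ref{prop:known}~(i), and the pair $(2^{r-1}-1,2^{r-1}+1)$ gives parameters in Proposition~\ref{prop:known}~(iii). Every admissible pair has $a\equiv3\pmod4$ (Lemma~\ref{lem:jacobi}). It follows that for every other admissible pair, neither $a/2^r$ nor $b/2^r$ occurs in \eqref{eq:old}, so that we obtain a new family of parameters. The new pairs with $r\le5$ are listed below, together with the exponents $j$ for which $m=2^j$ satisfies \eqref{eq:adm}.
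\[
\begin{array}{c|ccccccc}
(a,b)&(3,13)&(11,5)&(3,29)&(7,25)&(19,13)&(23,9)&(27,5)\\ \hline
j&6\bmod 12&10\bmod 20&14\bmod 28&30\bmod 60&18\bmod 36&33\bmod 66&18\bmod 36
\end{array}
\]
We have not estimated $m_0$. For instance, we do not decide whether the first member $(26624,5056,960)$ of the family $(a,b)=(3,13)$ exists.

The numbers $a/2^r$ arising from admissible pairs turn out to be dense in $[0,1]$. This gives the following result, in contrast with \eqref{eq:old}.

\begin{theorem}\label{thm:density}
For every $\alpha\in[0,1]$, there exists a sequence of abelian difference sets with $v\to\infty$ and $k/v\to\alpha$.
\end{theorem}

As far as we know, this was open even for symmetric designs with no assumption on automorphisms (see \cite{IS} for the classical families). The same blocks also yield graphs.

\begin{corollary}\label{cor:srg}
For every $\alpha\in[0,1]$, there exist symmetric $(v,k,\lambda)$ designs, and strongly regular graphs with parameters $(v,k,\lambda,\lambda)$, such that $v\to\infty$ and $k/v\to\alpha$.
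\end{corollary}

Our blocks are defined by decision trees in which every node tests a new variable; Fourier expansions of decision trees are a standard tool in the theory of Boolean functions \cite[Chapter~3]{OD}. We label the trees so that all nonzero values of nontrivial characters on a block have the same modulus. It then remains to partition the nontrivial characters into the supports of such blocks. For this we combine Wilson's cyclotomic method \cite{W}, a vector space partition in the style of Beutelspacher \cite{Be}, and the strategy of first solving the problem over $\Z$ and then removing negative terms by exchanges. That strategy is central in \cite{K,KSS}, and a related passage to higher dimension appears in \cite{GLT}. No result of these papers is assumed here.

\section{Partitions of binary vector spaces}\label{sec:part}

All vector spaces in this paper are finite, and are over $\F_2$ unless stated otherwise. For a vector space $U$ we write $U^\ast=U\setminus\{0\}$. In integral linear combinations, subsets are identified with their indicator functions.

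Let $\gamma$ be a primitive element of $\F_Q$ and let $s$ divide $Q-1$. The \emph{cyclotomic classes} of order $s$ are the cosets $C_i=\gamma^i\langle\gamma^s\rangle$, $0\le i<s$. Multiplicative characters are extended by $\chi(0)=0$. We will use Weil's bound in the following form.

\begin{theorem}\label{thm:weil}{\em (\cite[Theorem~5.41]{LN})}
Let $\chi$ be a multiplicative character of order $s>1$ of $\F_Q$. Let $f\in\F_Q[t]$ be a monic polynomial of positive degree which is not an $s$th power and has $\delta$ distinct roots in its splitting field. Then $\big|\sum_{t\in\F_Q}\chi(f(t))\big|\le(\delta-1)\sqrt Q$.
\end{theorem}

Throughout this section, $\Sigma=\{z_0,\ldots,z_{s-1}\}$ is a fixed set of nonzero vectors, where $s>1$ is odd. Let $S$ be its span and put $e=\dim S$.

\begin{definition}
{\em A \emph{copy} of $\Sigma$ in a vector space $U$ is the image of $\Sigma$ under an injective linear map $S\to U$. A subset of $U$ is \emph{partitionable} if it is a disjoint union of copies of $\Sigma$.}
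\end{definition}

\begin{lemma}\label{lem:cyc}
There exists $u\ge1$ such that $s\mid 2^u-1$ and $U^\ast$ is partitionable whenever $\dim U=u$.
\end{lemma}

\begin{proof}
Since $s$ is odd, there are arbitrarily large $Q=2^u$ with $s\mid Q-1$. It suffices to find an injective linear map $\iota:S\to\F_Q$ with $\iota(z_i)\in C_i$ for all $i$. Indeed, the copies $c\,\iota(\Sigma)$, $c\in C_0$, then partition $\F_Q^\ast$.

Let $\chi$ be a multiplicative character of order $s$. The number of linear maps $\iota$ with $\iota(z_i)\in C_i$ for all $i$ is
\begin{equation}\label{eq:count}
s^{-s}\sum_{1\le j_0,\ldots,j_{s-1}\le s}\ \sum_{\iota}\ \prod_{l=0}^{s-1}\chi\big(\gamma^{-l}\iota(z_l)\big)^{j_l}.
\end{equation}
Implied constants below depend only on $\Sigma$. There are $Q^e$ linear maps, of which $O(Q^{e-1})$ are not injective. Hence the sum over $\iota$ is $Q^e+O(Q^{e-1})$ when all $j_l$ equal $s$.

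Suppose that $j_i<s$ for some $i$. Write $S=\langle z_i\rangle\oplus S'$, and describe $\iota$ by $t=\iota(z_i)$ and by its restriction $\iota'$ to $S'$. The maps for which $\iota'$ is not injective contribute $O(Q^{e-1})$. If $\iota'$ is injective, then for the $z_l\notin S'$ we have $\iota(z_l)=t+\beta_l$ with distinct $\beta_l\in\F_Q$, while the other $\iota(z_l)$ do not depend on $t$. The polynomial $\prod_{z_l\notin S'}(t+\beta_l)^{j_l}$ has a root of multiplicity $j_i$, so it is not an $s$th power. By Theorem~\ref{thm:weil}, the sum over $t$ is $O(\sqrt Q)$.

Thus \eqref{eq:count} equals $s^{-s}Q^e+O(Q^{e-1/2})$. For large $Q$, this exceeds the number of noninjective maps.
\end{proof}

We fix such a $u$ and put $Q=2^u$. A set $U^\ast$ with $\dim U=u$ will be called a \emph{cell}, so that every cell is partitionable. Tensor products are taken over $\F_2$. Note that the tensors $t\otimes x$ with $t\ne0$ and $x\neq0$ are pairwise distinct.

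\begin{lemma}\label{lem:extend}
Let $W\subseteq U$ be vector spaces with $\dim W=w\ge u$ and $\dim U=w+\ell$. Let $\mathcal N$ be a family of disjoint copies of $\Sigma$ contained in $U\setminus W$. Then there exists a vector space $V\supseteq U$ of dimension $w+u\ell$ such that $V\setminus W$ has a partition into copies of $\Sigma$ which includes $\mathcal N$.
\end{lemma}

\begin{proof}
Write $U=W\oplus U'$, and put $V=W\oplus(\F_Q\otimes U')$, where $U'$ is identified with $1\otimes U'$. Identify $W$ with the field $\F_{2^w}$, and choose an injective linear map $\theta:\F_Q\to W$ with $\theta(1)=1$. For $t\in\F_Q$ and $p=(y,z)\in V$, define
\[
t*p=(\theta(t)y,\ tz).
\]
This product is bilinear, $1*p=p$, and $p\mapsto t*p$ is injective for $t\ne0$. If $p\notin W$, then $E_p=\{t*p\mid t\in\F_Q^\ast\}$ is a cell.

Distinct nonzero vectors of $U'$ span distinct $\F_Q$-lines of $\F_Q\otimes U'$. We may therefore choose a set $R$ which contains $U'\setminus\{0\}$ and consists of one nonzero vector from each $\F_Q$-line. Every element of $V\setminus W$ is uniquely of the form $t*(y,z)$ with $t\in\F_Q^\ast$, $y\in W$ and $z\in R$. So the cells $E_p$, $p\in W\times R$, partition $V\setminus W$, and $W\times R$ contains $U\setminus W$.

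For $N\in\mathcal N$, the copies $t*N$, $t\in\F_Q^\ast$, partition $\bigcup_{p\in N}E_p$, and one of them is $N$. Each of the remaining cells is partitioned by Lemma~\ref{lem:cyc}.
\end{proof}

We can now prove the main result of the section.

\begin{theorem}\label{thm:tiling}
Let $W$ be a vector space of dimension $w\ge u$, and let $X\subseteq W^\ast$ be a set which is an integral linear combination of copies of $\Sigma$ in $W$. If $\ell$ is sufficiently large and $V\supseteq W$ has dimension $w+u\ell$, then $X\cup(V\setminus W)$ is partitionable.
\end{theorem}

\begin{proof}
We will repeatedly enlarge the ambient space, starting from $W$. Suppose that a subspace of a new space $Z$ has been identified with a subspace of the current ambient space $U$. To \emph{adjoin} $Z$ means to replace $U$ by a space which contains $U$ and $Z$, and in which they meet exactly in that subspace.

\smallskip
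\emph{Step 1.} Write $X=\sum_i\epsilon_iT_i$, where $\epsilon_i=\pm1$ and the $T_i$ are copies of $\Sigma$ in $W$, with repetitions allowed. For each $i$ in turn, adjoin a new space $Z_i=\F_Q\otimes\langle T_i\rangle$, identifying $1\otimes\langle T_i\rangle$ with $\langle T_i\rangle$. Summing the array $\{t\otimes x\mid t\in\F_Q^\ast,\ x\in T_i\}$ by columns and by rows gives
\[
T_i=\sum_{x\in T_i}\F_Q^\ast\otimes x\ -\sum_{t\in\F_Q\setminus\F_2}t\otimes T_i .
\]
Each column $\F_Q^\ast\otimes x$ is a cell which meets $W$ only in $x$. Each row $t\otimes T_i$ with $t\ne1$ is a copy of $\Sigma$ disjoint from $W$. Moreover, $Z_i\cap Z_j\subseteq W$ for $i\neq j$. After substitution, $X$ is a signed sum of partitionable sets with the following property.
\begin{itemize}
\item[($*$)] Each point outside $W$ lies in at most one positive term and in at most one negative term.
\end{itemize}
The terms which meet $W$ are cells, each containing a single point of $W$. Two of them through the same point $x\in W$ come from different $Z_i$, and so have only $x$ in common.

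\smallskip
\emph{Step 2.} For $x\in W^\ast$, the number of positive cells through $x$ exceeds the number of negative cells through $x$ by $1$ if $x\in X$, and by $0$ otherwise. Hence we can match the negative cells through $x$ with distinct positive cells through $x$. We treat the matched pairs one at a time.

Let $E^+$ and $E^-$ be the positive and the negative cell of a pair, and let $x$ be their common point. Adjoin $Z=\F_Q\otimes\langle E^+\rangle$ as follows. Identify $1\otimes\langle E^+\rangle$ with $\langle E^+\rangle$, and identify $\F_Q\otimes x$ with $\langle E^-\rangle$ by a linear isomorphism taking $1\otimes x$ to $x$. These identifications are compatible, because $\langle E^+\rangle\cap\langle E^-\rangle=\{0,x\}$. In the array $\{t\otimes y\mid t\in\F_Q^\ast,\ y\in E^+\}$, all rows and columns are cells. The row $t=1$ is $E^+$ and the column $y=x$ is $E^-$. Therefore
\begin{equation}\label{eq:exchange}
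E^+-E^-=\sum_{y\in E^+\setminus\{x\}}\F_Q^\ast\otimes y\ -\sum_{t\in\F_Q\setminus\F_2}t\otimes E^+ .
\end{equation}
An entry $t\otimes y$ with $t\ne1$ and $y\ne x$ has nonzero image in $(\F_Q/\F_2)\otimes(\langle E^+\rangle/\langle x\rangle)$, whereas the identified subspace has image zero. So such an entry lies outside the previous ambient space.

On the right-hand side of \eqref{eq:exchange}, each of these new points lies in one positive and one negative term. Each point of $E^+\setminus\{x\}$ lies in just one term, which is positive. Each point of $E^-\setminus\{x\}$ lies in just one term, which is negative. No term meets $W$. Consequently, substituting \eqref{eq:exchange} preserves $(*)$ and removes one negative term meeting $W$.

\smallskip
\emph{Step 3.} When all pairs have been treated, no negative term meets $W$. By $(*)$, the negative terms are pairwise disjoint, and the positive terms partition the union of $X$ and the negative terms. Splitting all terms into copies of $\Sigma$, we obtain a space $U\supseteq W$ and two families $\mathcal P$ and $\mathcal N$, each consisting of disjoint copies in $U$, such that
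\[
\bigcup\mathcal N\subseteq U\setminus W\qquad\text{and}\qquad\bigcup\mathcal P=X\cup\bigcup\mathcal N.
\]
For any $\ell\ge\dim U-w$, enlarge $U$ to dimension $w+\ell$ and apply Lemma~\ref{lem:extend}. In the resulting partition of $V\setminus W$, replace $\mathcal N$ by $\mathcal P$. This partitions $X\cup(V\setminus W)$. Any two spaces of the same dimension containing $W$ are isomorphic by a map fixing $W$ pointwise, so the theorem follows.
\end{proof}

\section{Difference sets from decision trees}\label{sec:ds}

Fix $r\ge3$ and an integer $c$ with $0\le c\le2^r$. We regard the binary words $\sigma$ of length $|\sigma|\le r$ as the nodes of a complete binary tree, rooted at the empty word $\varnothing$. Label the nodes by
\[
c_\varnothing=c,\qquad c_{\sigma0}=\lfloor c_\sigma/2\rfloor,\qquad c_{\sigma1}=\lceil c_\sigma/2\rceil .
\]
Then $0\le c_\sigma\le2^{r-|\sigma|}$, so every leaf has label $0$ or $1$.

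Let $V=\F_2^d$, and choose linearly independent vectors $x_\sigma\in V$, one for each of the $2^r-1$ words with $|\sigma|<r$. Let $A_\sigma$ be the span of the $x_\tau$ with $\tau$ a proper prefix of $\sigma$. Each $y\in V$ determines a walk from the root to a leaf: from $\sigma$, go to $\sigma0$ if $x_\sigma\cdot y=0$, and to $\sigma1$ otherwise. Define
\begin{equation}\label{eq:B}
B:=\{y\in V\mid\text{the walk of $y$ ends at a leaf with label }1\}
\end{equation}
and
\begin{equation}\label{eq:T}
T:=\bigcup_{|\sigma|<r,\ c_\sigma\text{ odd}}(x_\sigma+A_\sigma).
\end{equation}
We call $T$ a \emph{$c$-tile} and $B$ its \emph{block}. The following properties are immediate.
\begin{itemize}
\item[(i)] The cosets in \eqref{eq:T} are disjoint and do not contain $0$, since $x_\sigma$ is the deepest basis vector occurring in any element of $x_\sigma+A_\sigma$.
\item[(ii)] In a space of dimension at least $2^r-1$, the copies of a fixed $c$-tile are exactly the $c$-tiles.
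\item[(iii)] If $c<2^r$, then $0\notin B$.
\end{itemize}

\subsection{Character values of $B$}
The characters of $V$ are $\psi_z(y)=(-1)^{z\cdot y}$, $z\in V$. We write $\psi_z(B)=\sum_{y\in B}\psi_z(y)$.

\begin{proposition}\label{prop:char}
Put $m=2^{d-r}$. Then $|B|=cm$, $|T|=c(2^r-c)$, and for $z\neq0$,
\[
\psi_z(B)=\begin{cases}\pm m,&\text{ if }z\in T,\\ 0,&\text{ if }z\notin T.\end{cases}
\]
\end{proposition}

\begin{proof}
For $0\le i\le r$, let $f_i(y)=2^{i-r}c_\sigma$, where $\sigma$ is the node of depth $i$ on the walk of $y$. Thus $f_0=c/2^r$, and $f_r$ is the indicator function of $B$.

Let $|\sigma|=i<r$, and let $Y_\sigma$ be the set of $y$ whose walk visits $\sigma$. On $Y_\sigma$, the difference $f_{i+1}-f_i$ is $0$ if $c_\sigma$ is even, and is $-2^{i-r}\psi_{x_\sigma}$ if $c_\sigma$ is odd. The indicator function of $Y_\sigma$ is a product of factors $(1\pm\psi_{x_\tau})/2$, one for each proper prefix $\tau$ of $\sigma$. It therefore has the form $2^{-i}\sum_{z\in A_\sigma}\pm\psi_z$. Summing over all $\sigma$ and using (i), we obtain
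\[
f_r=2^{-r}\Big(c+\sum_{z\in T}\pm\psi_z\Big).
\]
This gives $|B|$ and the character values. Finally, Parseval's identity reads $m^2(c^2+|T|)=2^d|B|=2^rcm^2$.
\end{proof}

\subsection{Construction of difference sets}
Let $(a,b)$ be an admissible pair with $a+b=2^r$. By Proposition~\ref{prop:char}, an $a$-tile has odd size $ab$, and an $(a+1)$-tile has size $(a+1)(b-1)$. Since $\gcd(a,b)=1$, condition \eqref{eq:adm} for $m=2^{d-r}$ is equivalent to
\begin{equation}\label{eq:admd}
2^d\equiv b-a\pmod{ab}.
\end{equation}
This in turn says that $ab$ divides $2^d-1-(a+1)(b-1)$. Our aim is to partition $V^\ast$ into $a$-tiles and a single $(a+1)$-tile.

\begin{lemma}\label{lem:jacobi}
If $(a,b)$ is admissible, then $a\equiv3\pmod4$.
\end{lemma}

\begin{proof}
Since $b\equiv-a\pmod8$, the Jacobi symbols $(\frac2a)$ and $(\frac2b)$ are equal. For a power $m$ of $2$ satisfying \eqref{eq:adm}, we get $(\frac{-1}b)=(\frac mb)=(\frac ma)=1$. Hence $b\equiv1\pmod4$.
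\end{proof}

\begin{proposition}\label{prop:integral}
Let $W$ be a vector space of dimension $w\ge2^{r+1}$, where $2^w\equiv b-a\pmod{ab}$, and let $T'$ be an $(a+1)$-tile in $W$. Then $X=W^\ast\setminus T'$ is an integral linear combination of $a$-tiles in $W$.
\end{proposition}

\begin{proof}
Let $M$ be the group of integer-valued functions on $W^\ast$ modulo the subgroup generated by the $a$-tiles. Write $[Y]\in M$ for the class of a set $Y$. We show that $[X]$ is annihilated both by a power of $2$ and by an odd integer.

Consider the part of the union \eqref{eq:T} coming from a node $\sigma$ and its descendants. It is determined by the subspace $A_\sigma$, the label $c_\sigma$, and the vectors placed at these nodes, which are independent modulo $A_\sigma$. We call it a \emph{branch of type} $(A_\sigma,c_\sigma)$.

Suppose that the tree with root label $a$ has a node $\sigma$ of depth $i$ with label $c'$, and let $A$ be any $i$-dimensional subspace of $W$. Then any two branches of type $(A,c')$ in $W$ have the same class, which we denote by $\beta(A,c')$. To see this, place a basis of $A$ at the ancestors of $\sigma$, and place the vectors of either branch at $\sigma$ and its descendants. Since $w\ge2^{r+1}$, we can choose vectors for the other nodes which are independent modulo the span of $A$ and the vectors of both branches. This gives two $a$-tiles which differ only in the two branches.

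\smallskip
\emph{A power of $2$ annihilates $[X]$.} We work in $M\otimes\Z[1/2]$, and prove the following by downward induction on $i\le r-1$: for each $i$-dimensional subspace $A$, all cosets of $A$ other than $A$ itself have the same class.

The labels at depth $r-1$ lie in $\{0,1,2\}$ and have odd sum $a$, so one of them is $1$. A branch of type $(A,1)$ with $\dim A=r-1$ is an arbitrary coset $x+A\ne A$. This settles the case $i=r-1$.

Now let $\dim A=i<r-1$, and let $\phi(x)$ be the class of the coset $x\in(W/A)^\ast$. By induction, for $t\in(W/A)^\ast$ the element $\rho(t)=\phi(x)+\phi(x+t)$ does not depend on $x\notin\{0,t\}$. Given distinct nonzero $t,t'$, sum $\phi$ over a coset of $\langle t,t'\rangle$ not containing $0$. This gives $2\rho(t)=2\rho(t')$, so $\rho$ is constant. Hence $\phi(x)+\phi(z)=\phi(y)+\phi(z)$ for distinct nonzero $x,y,z$, and $\phi$ is constant.

The case $i=0$ shows that all points of $W^\ast$ have the same class. This class is annihilated by $ab$, the size of an $a$-tile. Since $ab$ divides $|X|$, the image of $[X]$ in $M\otimes\Z[1/2]$ is zero.

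\smallskip
\emph{An odd integer annihilates $[X]$.} By Lemma~\ref{lem:jacobi}, we may write $a+1=4c'$. In the tree with root label $a$, the node $1$ has label $2c'$, and both of its children have label $c'$. Since $2c'$ is even, a branch of type $(A,2c')$ with $\dim A=1$ is a disjoint union of two branches of type $(A',c')$. Here $A'$ may be any $2$-dimensional subspace containing $A$. Thus $\beta(A,2c')=2\beta(A',c')$. Any two $1$-dimensional subspaces lie in a common $A'$, so $\beta(A,2c')$ does not depend on $A$. An $(a+1)$-tile is a disjoint union of two branches of type $(\langle x_\varnothing\rangle,2c')$. Therefore all $(a+1)$-tiles in $W$ have the same class.

Identify $W$ with $\F_{2^w}$. For every $Y\subseteq W^\ast$ we have $\sum_{t\in W^\ast}tY=|Y|\,W^\ast$. Taking for $Y$ an $a$-tile and then $T'$, we obtain
\[
ab\,[W^\ast]=0\qquad\text{and}\qquad(2^w-1)[T']=|T'|\,[W^\ast].
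\]
Hence the odd integer $ab(2^w-1)$ annihilates $[X]=[W^\ast]-[T']$.
\end{proof}

\begin{corollary}\label{cor:partition}
For every sufficiently large $d$ satisfying \eqref{eq:admd}, the set $\F_2^d\setminus\{0\}$ is a disjoint union of one $(a+1)$-tile and $h-1$ $a$-tiles, where $h$ is as in Theorem~\ref{thm:main}.
\end{corollary}

\begin{proof}
Take $\Sigma$ to be an $a$-tile, and let $u$ be given by Lemma~\ref{lem:cyc}. Since $2^u\equiv1\pmod{ab}$, condition \eqref{eq:admd} depends only on $d$ modulo $u$. In each residue class satisfying it, fix $w\ge\max(u,2^{r+1})$. Proposition~\ref{prop:integral} and Theorem~\ref{thm:tiling} give the required partition for all large $d\equiv w\pmod u$. The number of $a$-tiles is $h-1$, because the definition of $h$ gives
\begin{equation}\label{eq:h}
abh+b-a=2^rm=2^d,
\end{equation}
that is, $(h-1)ab+(a+1)(b-1)=2^d-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
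We may assume that $(a,b)$ is admissible. Index the $h$ tiles of Corollary~\ref{cor:partition} by the elements of $K$, assigning the $(a+1)$-tile to the identity, and let $B_g$, $g\in K$, be their blocks. By Proposition~\ref{prop:char}, every nontrivial character of $V$ takes the value $\pm m$ on one block and vanishes on the others. So the blocks form a difference family of the kind described in Section~\ref{sec:intro}. Put
\[
D=\bigcup_{g\in K}B_g\times\{g\}\subseteq V\times K.
\]
Then $|D|=m(ah+1)=k$. We must verify the group ring identity
\begin{equation}\label{eq:ds}
DD^{(-1)}=m^2+\lambda\,(V\times K),
\end{equation}
where $\lambda=m(ah+1-m)$ and $D^{(-1)}$ is the set of inverses of the elements of $D$.

Each $\psi_z$ extends to a ring homomorphism $\Z[V\times K]\to\Z[K]$, and it suffices to check \eqref{eq:ds} under all of these. If $z\ne0$, then $\psi_z(D)=\epsilon mg$ and $\psi_z(D^{(-1)})=\epsilon mg^{-1}$ for some $g\in K$ and $\epsilon=\pm1$. Both sides of \eqref{eq:ds} then map to $m^2$. If $z=0$, then $D$ and $D^{(-1)}$ both map to $m(aK+1)$. The two sides of \eqref{eq:ds} map to
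\[
m^2+m^2a(ah+2)K\qquad\text{and}\qquad m^2+2^rm\lambda K,
\]
respectively. These are equal, since \eqref{eq:h} and $a+b=2^r$ give $2^r(ah+1-m)=a(ah+2)$.
\end{proof}

\subsection{Densities}
To find enough admissible pairs, we use a theorem of Gauss and the Siegel--Walfisz theorem for $\Z[i]$.

\begin{theorem}\label{thm:gauss}{\em (\cite[Theorem~4.23]{Cox})}
Let $p\equiv1\pmod4$ be a prime. Then $2$ is a fourth power modulo $p$ if and only if $p=x^2+64y^2$ for some integers $x,y$.
\end{theorem}

\begin{theorem}\label{thm:sw}{\em (\cite{Mi,Go})}
For every $A>0$, there exists $\kappa>0$ with the following property. Let $\mathfrak q$ be a nonzero ideal of $\Z[i]$ of norm at most $(\log x)^A$, and let $H$ be the number of ray classes modulo $\mathfrak q$. Then each ray class contains $\mathrm{Li}(x)/H+O_A\big(x\exp(-\kappa\sqrt{\log x})\big)$ prime ideals of norm at most $x$.
\end{theorem}

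\begin{proposition}\label{prop:dense}
Let $0<\eta<\eta'<1$. For all sufficiently large $r$, there exists an admissible pair $(a,b)$ with $a+b=2^r$ and $\eta<b/2^r\le\eta'$.
\end{proposition}

\begin{proof}
Put $N=2^r$, and choose $t$ with $(\log N)^3\le2^t<2(\log N)^3$. We take $b$ to be a suitable prime.

For each of the $2^{t-3}$ odd residues $y$ modulo $2^{t-2}$, there exists $x\equiv1\pmod4$ with $x^2+16y^2\equiv1\pmod{2^t}$. The resulting Gaussian integers $x+4yi$ are distinct modulo $2^t$, and all are congruent to $1$ modulo $4$. They therefore represent $2^{t-3}$ different ray classes modulo $2^t$, out of $2^{2t-3}$ in total. By Theorem~\ref{thm:sw}, these classes together contain
\[
(1+o(1))\,\frac{(\eta'-\eta)N}{2^t\log N}
\]
prime ideals with norm in $(\eta N,\eta'N]$. Each of these ideals has a generator $x+4yi$ with $x$ and $y$ odd, so its norm is a rational prime. Each rational prime arises at most twice. Hence this interval contains $\gg N/(\log N)^4$ primes
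\[
p=x^2+16y^2\equiv1\pmod{2^t},\qquad y\text{ odd}.
\]
The representation of a prime as a sum of two squares is unique, so by Theorem~\ref{thm:gauss}, $2$ is not a fourth power modulo such a $p$. Consequently, the order $o_p$ of $2$ modulo $p$ is divisible by $L=2^{t-1}$.

Put $a=N-p$, so that $a\equiv-1\pmod L$. If $a$ has a prime factor congruent to $1$ modulo $L$, then $a=(Ln_1+1)(Ln_2-1)$ with $n_1,n_2\ge1$ and $n_1n_2\le2N/L^2$. The number of such pairs $(n_1,n_2)$ is $O(N\log N/L^2)=O(N/(\log N)^5)$. So for large $r$, we can choose $p$ such that $a$ has no such prime factor. The order $o_a$ of $2$ modulo $a$ is then not divisible by $L$.

Let $j$ be the product of $o_p/2$ and the odd part of $o_a$. Then $j$ is an odd multiple of $o_p/2$, so $2^j\equiv-1\pmod p$. Also $L/2$ divides $j$, whence $o_a\mid j$ and $2^j\equiv1\pmod a$. Thus $(a,p)$ is admissible.
\end{proof}

For a fixed admissible pair, the density in \eqref{eq:par} is $a/2^r+1/(2^rh)$, and $h\to\infty$ as $m\to\infty$. Taking $K$ to be cyclic, we deduce Theorem~\ref{thm:density} from Theorem~\ref{thm:main} and Proposition~\ref{prop:dense}.

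\begin{proof}[Proof of Corollary~\ref{cor:srg}]
The designs are the developments of the difference sets. For the graphs, we arrange the blocks according to a Latin square, in the manner of Wallis \cite{Wa}. The integer $h$ is a sum of two odd integers. Hence a one-factorization of the complete graph on $h$ vertices gives a symmetric Latin square $\Lambda$ of order $h$ with constant diagonal. Use the blocks as its symbols, with the block of an $a$-tile on the diagonal. Join two vertices $(y,i)$ and $(y',i')$ of $V\times\{1,\ldots,h\}$ if $y+y'\in\Lambda(i,i')$. By (iii), the graph has no loops.

The characters of $V$ decompose the adjacency matrix into $h\times h$ matrices. These are $\pm mP_z$ for $z\ne0$, and $m(aJ+P_0)$ for $z=0$, where the $P_z$ are symmetric permutation matrices and $J$ is the all-one matrix. Their squares are $m^2I$ and $m^2I+m^2a(ah+2)J=m^2I+2^d\lambda J$, respectively. So the square of the adjacency matrix is $m^2I+\lambda J$. The graph is therefore strongly regular with parameters $(v,k,\lambda,\lambda)$ given by \eqref{eq:par}, and Proposition~\ref{prop:dense} completes the proof.
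\end{proof}

\end{document}
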